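\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\def\R{\mathbb{R}}
\def\Pn{\mathbb{P}_n}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}

\begin{document}
\title{Semiparametric robust location estimation\\ with symmetric errors in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer the question, raised by Prasad et al. (2020) and solved for two special families by Novikov et al. (2023), of how accurately an efficient algorithm can locate the center of a symmetric distribution on $\R^d$ when a fraction $\eps$ of the sample is corrupted. For every $k\ge2$ we construct a minimum contrast estimator whose error is of order $\eps+k^{-1/2}\eps^{1-1/(2k)}$, with sample size and running time polynomial in $d^k$ and $1/\eps$. It applies to every centrally symmetric law and needs neither moments nor knowledge of the scale. For this class, no dimension-free error below $\sqrt\eps$ was known in polynomial time, even with bounded covariance. The minimax error $O(\eps)$ is reached with $k\sim\log(1/\eps)/\log\log(1/\eps)$. A statistical query lower bound matches the whole trade-off, up to constant factors in the error and in the exponent of $d$.
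\end{abstract}

\section{Introduction}

This paper deals with the multivariate location model with symmetric errors, observed after an arbitrary corruption. The clean data are
\begin{equation}\label{model}
Y_i^0=\theta_0+\xi_i,\qquad i=1,\dots,n,
\end{equation}
where $\theta_0\in\R^d$, $d\ge2$, and the $\xi_i$'s are i.i.d. copies of a vector $\xi$ having the same law as $-\xi$. An adversary inspects these data and hands us points $Y_1,\dots,Y_n$ subject only to
\begin{equation}\label{corruption}
\#\{i:\ Y_i\neq Y_i^0\}\le\eps n .
\end{equation}
The law of $\xi$ is an infinite-dimensional nuisance parameter. To measure its scale we fix a level $\alpha\in(0,1/2]$ and let $\rho>0$ be any number such that
\begin{equation}\label{scale}
\Pr(|\ip u\xi|\le\rho)\ge\alpha\quad\text{for all unit vectors }u .
\end{equation}
Such a number always exists. For $\alpha=1/2$ it is a bound on the median absolute deviation in each direction. We want to estimate $\theta_0$ in Euclidean norm, with an error free of $d$, by an algorithm whose cost is polynomial in $d$.

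The statistical side of the problem is well understood. It goes back to Huber (1964) on the line, and to the halfspace median of Tukey (1975) in higher dimension. Chen et al. (2018) proved that Tukey's median has the optimal error $O(\eps+\sqrt{d/n})$ for Gaussian and elliptical errors, and Zhu et al. (2020) studied it for halfspace-symmetric laws. Prasad et al. (2020), and recently Peng et al. (2026), showed that an error of order $\eps$ is attainable for general symmetric errors. No efficient implementation of these estimators is known, and Tukey's median is NP-hard to compute (Bernholt, 2006). Prasad et al. (2020) asked whether a comparable error can be obtained efficiently.

Polynomial-time robust estimators were introduced by Diakonikolas et al. (2016) and Lai et al. (2016). Those relevant here fall into two groups. The first group relies on moments. A bounded covariance gives the error $O(\sqrt\eps)$, see Diakonikolas et al. (2017a) and Steinhardt et al. (2018). Hopkins and Li (2018) and Kothari et al. (2018) obtained $O(\sqrt k\,\eps^{1-1/(2k)})$ when the moments of order $2k$ obey Gaussian bounds which have a sum-of-squares certificate. Moment certificates were later found for all sub-Gaussian laws by Diakonikolas et al. (2025) and for log-concave laws by Storozhenko (2026). Without a certificate or a known covariance, Hopkins and Li (2019) gave evidence that $\sqrt\eps$ is a computational barrier. Under bounded fourth moments, the best improvement we know of is the bound $O(d^{1/8}\eps^{3/4})$ of Hopkins and Tiegel (2026), which depends on the dimension. The second group relies on special kinds of symmetry. Novikov et al. (2023) obtained, without any moment, the error $O(\eps\sqrt{\log(1/\eps)})$ when the coordinates of $\xi$ carry independent random signs, and $O(\sqrt k\,\eps^{1-1/(2k)})$ in time $d^{O(k)}$ when $\xi$ is elliptical. For a general symmetric law we are not aware of any polynomial-time, dimension-free bound better than $\sqrt\eps$, even when the covariance is bounded.

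We show that central symmetry alone is enough. For every integer $k\ge2$, our estimator uses a sample size and a time polynomial in $d^k$ and $1/\eps$, and satisfies with high probability
\begin{equation}\label{rate}
\|\hat\theta_n-\theta_0\|\le C\rho\, r_k(\eps),\qquad r_k(\eps):=\eps+\frac{\eps^{1-1/(2k)}}{\sqrt k},
\end{equation}
where $C$ depends only on $\alpha$. Every error $\eps^{1-c}$, $c>0$, is thus reached in polynomial time, and the minimax error $O(\eps)$ in quasi-polynomial time. We also prove that statistical query algorithms cannot improve this trade-off, even in its dependence on $k$. The starting point is the contrast that Butucea, Ngueyep Tzoumpe and Vandekerkhove (2014) used for mixtures of regressions, which eliminates an unknown symmetric noise by testing the data against sine functions.

\medskip
\noindent{\it Examples of symmetric errors.}
\begin{enumerate}[i)]
\item (Paired experiments) If two measurements differ by a shift $\theta_0$ and their noises $(U,U')$ are exchangeable, their difference follows (\ref{model}) with $\xi=U-U'$. The coordinates may have any dependence structure.
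\item (Bounded covariance) A symmetric law with covariance $\Sigma$ satisfies (\ref{scale}) with $\alpha=1/2$ and $\rho=(2\|\Sigma\|)^{1/2}$.
\item (Mixtures) If a symmetric law satisfies (\ref{scale}), so does its balanced mixture with any other zero-symmetric law, with the same $\rho$ and with $\alpha/2$ in place of $\alpha$.
\end{enumerate}

We describe the method in Section 2 and state the upper and lower bounds in Section 3. Section 4 gives the full algorithm and its cost, and Section 5 specializes the result to elliptical errors. The main proofs are collected in Section 6.

\section{Estimation method}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. For a positive definite matrix $M$ we set $\ip xy_M=x^\top My$ and $\|x\|_M^2=\ip xx_M$. The symbol $\Pn$ denotes the average over $i=1,\dots,n$.

\subsection{Robust location as a symmetry problem}

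Butucea et al. (2014) divide the Fourier transform of the data by its parametric factor, and observe that the ratio is real only at the true parameter. In model (\ref{model}) this factor is $e^{i\ip v\theta}$. For a law $Q$ with characteristic function $Q^*$ we are led to
$$
S(\theta)=\sup_{v\in\R^d}\left|\Im\left(\frac{Q^*(v)}{e^{i\ip v\theta}}\right)\right|
=\sup_{v\in\R^d}\left|\int\sin\ip v{y-\theta}\,dQ(y)\right|.
$$
Since the sine is bounded, their observation survives contamination.

\begin{theorem}\label{ident}{\bf (Contrast property under contamination)}
Let $Q$ be within total variation distance $\eps$ of the law of $\theta_0+\xi$, where $\xi$ is symmetric and satisfies (\ref{scale}). Then $S(\theta_0)\le2\eps$ and, for all $\theta\in\R^d$,
$$S(\theta)\ge\frac{\alpha^2}{12}\min\Big(1,\frac{\|\theta-\theta_0\|}\rho\Big)-2\eps .$$
\end{theorem}

\begin{proof}
Up to an error $2\eps$, the integral equals $\sin\ip v{\theta_0-\theta}f^*(v)$, where $f^*(v)=E\cos\ip v\xi$. This gives the first claim. Write $\theta_0-\theta=\Delta u$ with $\|u\|=1$, $\Delta\ge0$, and put $\rho'=\max(\rho,\Delta)$, $W=\ip u\xi/(2\rho')$. Then
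$\int_{-1}^1(1-|s|)f^*(su/\rho')\,ds=E[(\sin W/W)^2]\ge0.9\alpha$.
The range $|s|<\alpha/5$ contributes at most $0.4\alpha$, so $f^*(su/\rho')\ge\alpha/2$ for some $s\in[\alpha/5,1]$. For this $s$ we have $\sin(s\Delta/\rho')\ge\alpha\Delta/(6\rho')$.
\end{proof}

A minimizer of $S$ therefore has the known optimal error $O(\rho\eps)$. However, the supremum over $v$ is not a concave problem, and an average over $v$ would miss a corruption confined to one direction. The problem becomes concave if we replace the sines by their Taylor polynomials and then maximize over all odd polynomials. This requires light tails, which we do not have.

We get around this by noting that \emph{an odd map preserves symmetry}. We learn from the corrupted data an odd map $\psi:\R^d\to\R^d$ whose output has light tails and still responds to a shift in every direction. The contrast is then applied to the transformed data. To build $\psi$ we add Gaussian noise to the data and project onto convex bodies. Lemma \ref{key} shows that the projection keeps the response to a shift as soon as the body is large for the \emph{added} noise. This is why no higher moment of $\xi$ has to be certified.

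\medskip
\noindent{\it Remark.} The Fourier contrast first appeared, for mixtures of densities, in Butucea and Vandekerkhove (2014); for tests of symmetry see Feuerverger and Mureika (1977). Diakonikolas et al. (2026b) use Fourier methods under mean-shift contamination of a known noise. Fixed odd clipping maps are combined with sums of squares in Novikov et al. (2023). Gaussian smoothing of symmetric data is used by Stone (1975) and Gupta et al. (2023). The quantity bounded in Lemma \ref{key} is a weighted version of the degrees of freedom of a projection (Meyer and Woodroofe, 2000), and the lemma is inspired by the projection argument of Rothvoss (2017) in discrepancy theory. We combine the projections by the online gradient method of Zinkevich (2003); regret bounds were applied to robust estimation by Hopkins et al. (2020), among others.

\subsection{Estimation procedure}\label{procedure}

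Fix $k\ge2$ and set
$$
B=\frac{100}{\alpha^3},\quad \kappa=\frac\alpha{25},\quad \gamma=\frac{\kappa^2}{8B^2},\quad
\Lambda=\Big(\frac{d^2}\gamma\Big)^k,\quad h=\frac\kappa{2\Lambda^2},\quad T=\Big\lceil\frac{16d^{2k}\Lambda^2}{\kappa^2}\Big\rceil .
$$
Tails will be measured by the convex polynomial $\omega(s)=\sum_{j=1}^k s^{2j}/(4^jj!)$, a truncation of $e^{s^2/4}-1$. We draw once and for all i.i.d. $\cN(0,I_d)$ vectors $G_1,\dots,G_n$, independent of the clean data. Given a pilot value $\theta$ and a smoothing level $\sigma>0$, put
\begin{equation}\label{X}
X_i=\frac{Y_i-\theta}\sigma+G_i,\qquad \delta_0=\frac{\theta_0-\theta}\sigma .
\end{equation}
We now describe one step of the method, whose aim is to estimate $\delta_0$.

\medskip
\noindent{\it Pseudo-expectations.} Let $\cL$ be the set of linear functionals $L$ on the homogeneous polynomials of degree $2k$ in $u\in\R^d$ such that $L(\|u\|^{2k})=1$, and $L(q^2)\ge0$ for every homogeneous $q$ of degree $k$. This is the usual sum-of-squares relaxation of the unit sphere: it is convex and contains the evaluation at each unit vector. We apply $L$ to any even polynomial $q$ of degree at most $2k$ after multiplying its part of degree $2j$ by $\|u\|^{2k-2j}$. If $[q]$ is the coefficient vector of the polynomial so obtained, and $L$ is identified with $(L(u^\beta))_{|\beta|=2k}$, then $L(q)=\ip L{[q]}$. We have $0\le L(u^{2\beta})\le1$ for $|\beta|=k$, so all the coordinates of $L$ lie in $[-1,1]$ by the Cauchy--Schwarz inequality. The diameter of $\cL$ is thus at most $2d^k$.

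\medskip
\noindent{\it Projections.} Let $L_0$ be the average of the evaluations at the $d$ coordinate vectors. For $L\in\cL$ put $\bar L=(1-\gamma)L+\gamma L_0$ and
$$
M_L=\bar L(uu^\top),\qquad \Omega_L(y)=\bar L\big(\omega(\ip uy)\big),\qquad K_L=\{y\in\R^d:\ \Omega_L(y/B)\le1\}.
$$
Then $\tr M_L=1$ and $(\gamma/d)I_d\preceq M_L\preceq I_d$. The polynomial $\Omega_L$ is even and vanishes at $0$. It is convex, since its second derivative along $v$ is a positive combination of the numbers $\bar L(\ip uy^{2j-2}\ip uv^2)\ge0$. Hence
$$\Pi_L(x)=\arg\min_{y\in K_L}\|x-y\|_{M_L}$$
is well defined and odd. Since $\Omega_L(y)\ge\|y\|_{M_L}^2/4$, we have for all $x$
\begin{equation}\label{bounded}
\|\Pi_L(x)\|_{M_L}\le2B,\qquad \|\Pi_L(x)\|\le2B\sqrt{d/\gamma}.
\end{equation}

\noindent{\it The odd transformation.} To points $z=(z_1,\dots,z_n)$ we attach the even polynomial
$$
q_z(u)=\Pn\big[\ip u{z_i}\ip u{G_i}-\kappa\,\omega(\ip u{z_i}/B)\big].
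$$
Its first term rewards the response to a shift along $u$, and its second term penalizes the tails along $u$. Start from $L_1=L_0$. For $t=1,\dots,T$, let $q_t$ be the polynomial attached to the points $\Pi_{L_t}(X_i)$, and let $L_{t+1}$ be the Euclidean projection of $L_t-h[q_t]$ onto $\cL$. We say that $(\theta,\sigma)$ is \emph{accepted} if $L_t(q_t)\ge2\kappa$ for all $t\le T$. In that case we set
\begin{equation}\label{psi}
\psi=\frac1T\sum_{t=1}^T\Pi_{L_t},\qquad Z_i=\psi(X_i).
\end{equation}

\noindent{\it The empirical contrast.} Let $\cP$ be the set of odd polynomials on $\R^d$ of degree at most $k-1$ with all coefficients in $[-1,1]$. Define
\begin{equation}\label{contrast}
S_n(\delta)=\max_{p\in\cP}\ \Pn\Big[(1-\ip{G_i}\delta)\,p(Z_i)-(|p(Z_i)|-1)_+^2\Big].
\end{equation}
The weight $1-\ip{G_i}\delta$ is a linearized Gaussian likelihood ratio, which undoes a shift by $\delta$. The penalty forces $p$ to behave on the data like a bounded function. The expression being maximized is concave in $p$ and affine in $\delta$, so $S_n$ is convex. The updated estimate is
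\begin{equation}\label{update}
\theta^+=\theta+\sigma\hat\delta,\qquad \hat\delta\in\arg\min_{\|\delta\|\le1}S_n(\delta).
\end{equation}
The final estimator $\hat\theta_n$ iterates this step, as specified in Section \ref{algo}.

\section{Performance of the method}

In the upper bounds, the constants $C,C_0,C_1,c_1,\eps_0$ depend only on $\alpha$. We fix $\tau\in(0,1)$.

\medskip
\noindent{\bf A1.} The data follow (\ref{model})--(\ref{corruption}), and $\xi$ is symmetric and satisfies (\ref{scale}).

\medskip
\noindent{\bf A2.} We have $0<\eps\le\eps_0$, where $\eps_0$ is defined in (\ref{eps0}).

\medskip
\noindent{\bf A3.} We have $n\ge(C_0d)^{33k}\eps^{-2}\log(2/\tau)$, with $C_0$ large enough.

\medskip
\noindent{\it Remark.} The estimator takes only $\alpha$ and $k$ as inputs. It uses neither $\rho$ nor $\eps$.

\medskip
Lemma \ref{uniform} provides an event $\cE$ of probability at least $1-\tau$ which depends only on the $(\xi_i,G_i)$'s. The next two propositions hold on $\cE$ simultaneously for all corruptions and all pairs $(\theta,\sigma)$, so these may depend on the data in any way.

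\begin{proposition}\label{transform}
Assume {\bf A1--A3}. On $\cE$, the following holds whenever $\|\delta_0\|\le1$.
\begin{enumerate}[i)]
\item If $\sigma\ge\rho$, then $(\theta,\sigma)$ is accepted.
\item If $(\theta,\sigma)$ is accepted, then for all unit vectors $u$ and all $1\le j\le k$,
$$\Pn\big[\ip u{Z_i}\ip u{G_i}\big]\ge\kappa,\qquad \Pn\big[\ip u{Z_i}^{2j}\big]\le(2B)^{2j}j!/\gamma .$$
\end{enumerate}
\end{proposition}

\begin{proposition}\label{onestep}
Assume {\bf A1--A3}. On $\cE$, if $\|\delta_0\|\le1$ and $(\theta,\sigma)$ is accepted, then
$$\|\theta^+-\theta_0\|\le C_1\,\sigma\,r_k\big(\eps+\|\delta_0\|^2\big),\qquad\text{where }C_1=\frac{704B^2}{\kappa^2\sqrt\gamma}.$$
\end{proposition}

\begin{theorem}\label{main}{\bf (Rate of the estimator)}
Under {\bf A1--A3}, the estimator $\hat\theta_n$ is computable in time polynomial in the size of the data, and with probability at least $1-\tau$,
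$$\|\hat\theta_n-\theta_0\|\le4C_1\,\rho\left(\eps+\frac{\eps^{1-1/(2k)}}{\sqrt k}\right).$$
\end{theorem}

Let $k_\eps$ be the smallest $k\ge2$ with $k^k\ge1/\eps$, so that $k_\eps\sim\log(1/\eps)/\log\log(1/\eps)$. For $k=k_\eps$ the error is at most $8C_1\rho\eps$. No estimator can improve this order, even for Gaussian errors (Chen et al., 2018).

For smaller $k$ we prove optimality in the statistical query model of Kearns (1998). There an algorithm accesses the law $Q$ of the observations by choosing functions $f:\R^d\to[-1,1]$, adaptively and possibly at random. Each time it receives $\int f\,dQ$ up to an error called the tolerance. A tolerance $n^{-1/2}$ plays the role of a sample of size $n$.

\begin{theorem}\label{lower}{\bf (Computational lower bound)}
Let $k\ge1$ and $\eps>0$ satisfy $12\sqrt k\,\eps^{1/(2k)}\le1$, and let $d\ge d_0(k,\eps)$. Consider an algorithm making at most $\exp(d^{1/4})$ queries of tolerance $d^{-k/3}$. There exist a law $P$, symmetric about some $\theta_0$ and with covariance at most $2I_d$, a law $Q=(1-\eps)P+\eps P'$, and valid answers for $Q$, such that with probability at least $1/3$ the output $\tilde\theta$ satisfies
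$$\|\tilde\theta-\theta_0\|\ge\frac{\eps^{1-1/(2k)}}{70\sqrt k}.$$
\end{theorem}

The law $P$ satisfies (\ref{scale}) with $\rho=2$. Under the condition on $(k,\eps)$ the lower bound is at least $r_k(\eps)/76$. When the condition fails, $r_k(\eps)\le13\eps$ is already of minimax order. So cost $d^{O(k)}$ is enough for the error $C r_k(\eps)$, while going below a constant multiple of $r_k(\eps)$ is impossible or costs $d^{\Omega(k)}$ in this model. In particular, no statistical query algorithm of polynomial cost reaches $\eps\log^C(1/\eps)$ for all symmetric laws, although this is possible for Gaussian ones. Moreover, for $k=\lfloor k_\eps/2\rfloor$ we have $k^{-1/2}\eps^{-1/(2k)}\to\infty$ as $\eps\to0$. Hence an exponent of order $\log(1/\eps)/\log\log(1/\eps)$ is necessary for the error $O(\eps)$.

\medskip
\noindent{\it Remark.} The proof follows the hidden direction method of Diakonikolas et al. (2017b), based on Feldman et al. (2017). Related trade-offs were obtained by Diakonikolas et al. (2022) for sub-Gaussian laws and by Diakonikolas et al. (2026a) for confidence sets. What is specific here is that the inliers are exactly symmetric and that the factor $k^{-1/2}$ is sharp.

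\section{Computational behaviour}

\subsection{Algorithm}\label{algo}

Put $c_1=1/(64C_1^2)$, $N_0=\lceil\log_2(\sqrt d/c_1)\rceil$ and $N=N_0+\lceil\log_2n\rceil$.

\medskip
\noindent{\it Initialization}
\begin{enumerate}
\item For each coordinate $l$, let $a_l$ and $b_l$ be the smallest points at which the empirical distribution function of the $Y_{il}$'s reaches $1/2-\alpha/4$ and $1/2+\alpha/4$ respectively.
\item If $a=b$, return $a$. Otherwise set $\theta^{(0)}=a$ and $\sigma_0=\|b-a\|/c_1$.
\end{enumerate}

\noindent{\it Estimation}
\begin{enumerate}
\item For $j=0,\dots,N-1$, run the procedure of Section \ref{procedure} from $(\theta^{(j)},\sigma_j)$. If the pair is accepted, set $(\theta^{(j+1)},\sigma_{j+1})=(\theta^+,\sigma_j/2)$. If not, set $(\theta^{(j+1)},\sigma_{j+1})=(\theta^{(j)},2\sigma_j)$.
\item Return $\hat\theta_n=\theta^{(N)}$.
\end{enumerate}

\subsection{Running time}\label{cost}

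Each iteration needs $nT$ projections onto bodies $K_L$, $T$ projections onto $\cL$, and one minimization of $S_n$. Under {\bf A3}, both $T$ and $d^{2k}$ are at most $n$. All these problems are convex and well posed. The body $K_L$ is given by one explicit convex polynomial, contains the ball of radius $B$ and lies in the ball of radius $2B\sqrt{d/\gamma}$. The set $\cL$ is given by one semidefinite constraint, and the normalized Gaussian moments provide a point whose moment matrix is at least $(d+2k)^{-k}I$. The value $S_n(\delta)$ is the maximum of a concave, piecewise quadratic function over a cube. The ellipsoid method (Gr\"otschel et al., 1988) therefore solves each problem to accuracy $\zeta$ in time polynomial in the size of the data and in $\log(1/\zeta)$.

The proofs are written for exact solutions, with room for rounding. If the computed $L_t$'s lie in $\cL$ and every projection is accurate to $\zeta$, then $q_t$, $S_n$ and the regret bound (\ref{regret}) change by at most $n^{O(1)}\zeta$. The event $\cE$ is unaffected, being uniform in the $L_t$'s. The proofs leave margins $\kappa$ in (\ref{oracle}), $\kappa/2$ in (\ref{payoff}) and $\eps\ge1/n$ in (\ref{upper}), so $\zeta=n^{-O(1)}$ is sufficient.

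We have not optimized the constants or the exponent $33k$. They are far too large for practical use, and we report no simulations.

\section{Application to elliptical errors}

Novikov et al. (2023) consider $\xi=R\,\Sigma^{1/2}U$, where $\Sigma$ is unknown, $U$ is uniform on the sphere, and $R>0$ is independent of $U$ with $\Pr(R\le\sqrt{2d})\ge1/100$. Assuming $\tr\Sigma/\|\Sigma\|\ge Ck\log d$, they obtain the error $O(\|\Sigma\|^{1/2}\sqrt k\,\eps^{1-1/(2k)})$. The best choice of $k$ gives $O(\|\Sigma\|^{1/2}\eps\sqrt{\log(1/\eps)})$.

By Markov's inequality, $|\ip u{\Sigma^{1/2}U}|\le(2\|\Sigma\|/d)^{1/2}$ with probability at least $1/2$. So (\ref{scale}) holds with $\alpha=1/200$ and $\rho=2\|\Sigma\|^{1/2}$, and Theorem \ref{main} gives the error $O(\|\Sigma\|^{1/2}r_k(\eps))$. This removes the condition on $\Sigma$, replaces $\sqrt k$ by $1/\sqrt k$, and reaches the minimax error $O(\|\Sigma\|^{1/2}\eps)$. Their sample size has a smaller exponent than ours. Their result for errors with independent signs is not implied by ours, since it uses a coordinatewise scale and a nearly linear sample size.

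\section{Auxiliary results and main proofs}

Throughout, $G\sim\cN(0,I_d)$ is independent of $\xi$, $g\sim\cN(0,1)$, and $\clip(s)=\max(-2,\min(s,2))$. We take for $\eps_0$ the largest number such that
\begin{equation}\label{eps0}
\eps_0+4B\sqrt{2\eps_0}\le\alpha/20\qquad\text{and}\qquad 2C_1\eps_0^{3/4}\le c_1/4 .
\end{equation}

\begin{lemma}\label{key}{\bf (Response of a projection)}
For all $L\in\cL$ and $x\in\R^d$, with $M=M_L$,
$$E\ip G{\Pi_L(x+G)}_M\ \ge\ \max\Big(0,\ 1-\frac{\|x\|_M^2+2}{2B}\Big).$$
\end{lemma}

\begin{proof}
The left-hand side equals $\frac12E\ip G{\Pi_L(x+G)-\Pi_L(x-G)}_M$. This is nonnegative because a projection onto a convex set is monotone.

For the second bound, put $z=\Pi_L(x+G)$ and $w=x+G-z$. Since $z$ is the projection, every $y\in K_L$ satisfies
$$\ip wy_M\le\ip wz_M\le\tfrac14\|w+z\|_M^2=\tfrac14\|x+G\|_M^2 .$$
As $\Omega_L$ is convex and vanishes at $0$, the point $y=BG/(1+\Omega_L(G))$ belongs to $K_L$. Therefore
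\begin{equation}\label{residual}
\ip wG_M\le\frac{(1+\Omega_L(G))\,\|x+G\|_M^2}{4B}.
\end{equation}
Splitting $G$ along $u$ and its orthogonal complement, and using $\tr M=1$, we get the polynomial identities
\begin{align*}
E\ip uG^{2j}&=(2j-1)!!\,\|u\|^{2j},\\
E\big[\ip uG^{2j}\|G\|_M^2\big]&=(2j-1)!!\,\big(\|u\|^{2j}+2j\|u\|^{2j-2}u^\top Mu\big).
\end{align*}
Applying $\bar L$ gives respectively $Eg^{2j}$ and $(2j-1)!!\,(1+2j\tr M^2)\le Eg^{2j+2}$. Summing over $j$,
$$E[1+\Omega_L(G)]\le Ee^{g^2/4}=\sqrt2,\qquad E\big[(1+\Omega_L(G))\|G\|_M^2\big]\le E\big[g^2e^{g^2/4}\big]=2\sqrt2 .$$
The cross term $\ip xG_M$ in (\ref{residual}) contributes nothing, since $\Omega_L$ is even. Thus $E\ip wG_M\le(\|x\|_M^2+2)/(2B)$. We conclude by subtracting this from $E\ip{x+G}G_M=1$.
\end{proof}

The next lemma is a Gaussian rounding argument, of the kind used by Depersin and Lecu\'e (2022).

\begin{lemma}\label{smallball}
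Under (\ref{scale}), $\Pr(\|\xi\|_M\le8\alpha^{-3/2}\rho)\ge\alpha/2$ for every positive definite $M$ of trace one.
\end{lemma}

\begin{proof}
Let $V\sim\cN(0,M)$ be independent of $\xi$. We have $\Pr(|\ip V\xi|\le\rho\|V\|)\ge\alpha$ by (\ref{scale}), and $\Pr(\|V\|>2/\sqrt\alpha)\le\alpha/4$ by Markov's inequality. So the event $\{|\ip V\xi|\le2\rho/\sqrt\alpha\}$ has probability at least $3\alpha/4$. Given $\xi$, the variable $\ip V\xi$ is $\cN(0,\|\xi\|_M^2)$. The conditional probability of this event is thus at most $2\rho/(\sqrt\alpha\,\|\xi\|_M)$, which is below $\alpha/4$ when $\|\xi\|_M>8\alpha^{-3/2}\rho$. The claim follows.
\end{proof}

\begin{lemma}\label{odd}{\bf (Odd test functions)}
If $f:\R^d\to[-2,2]$ is odd and measurable, $\sigma>0$ and $\|\delta\|\le1$, then
$$\big|E\big[(1-\ip G\delta)\,f(\xi/\sigma+\delta+G)\big]\big|\le2\|\delta\|^2 .$$
\end{lemma}

\begin{proof}
Let $D=\exp(-\ip G\delta-\|\delta\|^2/2)$. A translation in the Gaussian integral gives $E[Df(\xi/\sigma+\delta+G)]=Ef(\xi/\sigma+G)$, which is zero by symmetry. Moreover
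$E(D-1+\ip G\delta)^2=e^{\|\delta\|^2}-1-\|\delta\|^2\le\|\delta\|^4$.
The Cauchy--Schwarz inequality ends the proof.
\end{proof}

\begin{lemma}\label{uniform}{\bf (Uniform deviations)}
Under {\bf A3}, there is an event $\cE$ of probability at least $1-\tau$ on which:
\begin{enumerate}[i)]
\item $\Pn[G_iG_i^\top]\preceq2I_d$;
\item for each coordinate $l$, the empirical distribution function of the $\xi_{il}$'s is uniformly within $\eps$ of the true one;
\item $|\Pn F(\xi_i,G_i)-EF(\xi,G)|\le\eps$ for every function $F$ of one of the two forms
$$\ip G{\Pi_L(\xi/\sigma+\delta+G)}_{M_L},\qquad
(1-\ip G\delta)\,\clip\Big(p\Big(\frac1T\sum_{t=1}^T\Pi_{L_t}(\xi/\sigma+\delta+G)\Big)\Big),$$
where $\sigma>0$, $\|\delta\|\le1$, $L,L_1,\dots,L_T\in\cL$ and $p\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item i) is the standard bound for a Gaussian sample covariance, and ii) follows from the Dvoretzky--Kiefer--Wolfowitz inequality and a union bound. For iii) we use two known facts.

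(a) Consider a parametrized family of sets defined by an existential formula over the reals, with at most $m$ variables in all and at most $m$ polynomial conditions of degree at most $m$. Its VC dimension is $O(m^3\log m)$. Indeed, the formula is equivalent to a quantifier-free one with $s=m^{O(m^2)}$ conditions of degree $\Delta=m^{O(m)}$ (Basu et al., 2006, Theorem 14.16). The VC dimension is then at most $2m\log_2(8e\Delta s)$ (Goldberg and Jerrum, 1995, Theorem 2.2).

(b) Suppose that the subgraphs of a pointwise measurable class have VC dimension at most $V$, and that the class has an envelope of sub-Gaussian norm at most $b$. Then $\sup_F|\Pn F-EF|\le Cb\sqrt{V\log(2/\tau)/n}$ with probability at least $1-\tau/4$ (van der Vaart and Wellner, 1996, Theorems 2.6.7, 2.14.1 and 2.14.5).

Since $0$ is interior to $K_L$, the relation $y=\Pi_L(x)$ holds if and only if there is $\lambda\ge0$ with
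$$M_L(x-y)=\lambda\nabla\Omega_L(y/B),\qquad\Omega_L(y/B)\le1,\qquad\lambda(\Omega_L(y/B)-1)=0 .$$
These conditions are polynomial in $(L,x,y,\lambda)$, of degree at most $2k+2$. Take $1/\sigma$, $\delta$, the $L_t$'s and the coefficients of $p$ as parameters. The subgraphs of both classes are then of the form (a), with $m\le CTd^{2k}\le(Cd)^{8k}$, so that $V\le(Cd)^{32k}$. The functions are continuous in their parameters, so the classes are pointwise measurable. By (\ref{bounded}) they have the envelope $2B(1+\|G\|)$, for which $b\le C\sqrt d$. Now (b) and {\bf A3} give iii).
\end{proof}

In the next two proofs, $X_i^0=\xi_i/\sigma+\delta_0+G_i$ is the clean version of $X_i$, and $I_i$ is the indicator of $\{Y_i\ne Y_i^0\}$, so that $\Pn I_i\le\eps$.

\medskip
\begin{proof}[Proof of Proposition \ref{transform}]
i) Let $L\in\cL$, $M=M_L$ and $z_i=\Pi_L(X_i)$. As $\sigma\ge\rho$ and $\|\delta_0\|_M\le1$, Lemma \ref{smallball} shows that $x=\xi/\sigma+\delta_0$ satisfies $\|x\|_M^2+2\le83\alpha^{-3}\le B$ with probability at least $\alpha/2$. Applying Lemma \ref{key} conditionally on $\xi$, we get
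$$E\ip G{\Pi_L(\xi/\sigma+\delta_0+G)}_M\ge\alpha/4 .$$
By (\ref{bounded}) and Lemma \ref{uniform} i),
$$\big|\Pn\ip{G_i}{\Pi_L(X_i)-\Pi_L(X_i^0)}_M\big|\le4B\,\Pn\big[I_i\|G_i\|_M\big]\le4B\sqrt{2\eps}.$$
With Lemma \ref{uniform} iii) and (\ref{eps0}), this gives $\Pn\ip{G_i}{z_i}_M\ge\alpha/5=5\kappa$. Every $z_i$, corrupted or not, lies in $K_L$. Hence
$$\bar L(q_z)=\Pn\big[\ip{G_i}{z_i}_M-\kappa\,\Omega_L(z_i/B)\big]\ge4\kappa .$$
On the other hand, (\ref{bounded}) and $\Pn\|G_i\|\le\sqrt{2d}$ yield
$\gamma L_0(q_z)\le(\gamma/d)\,\Pn\ip{z_i}{G_i}\le2B\sqrt{2\gamma}=\kappa$.
So $(1-\gamma)L(q_z)\ge3\kappa$. Taking $L=L_t$ we obtain
\begin{equation}\label{oracle}
L_t(q_t)\ge3\kappa\quad\text{for all }t,
\end{equation}
and the pair is accepted.

ii) We first bound $\|[q_t]\|$ by the $\ell_1$ norm of the coefficients, which is submultiplicative. By (\ref{bounded}), the points $z_i=\Pi_{L_t}(X_i)$ satisfy $\|z_i\|_1\le2Bd/\sqrt\gamma$. Also $\Pn\|G_i\|_1\le\sqrt2\,d$. Therefore
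$$\|[q_t]\|\le d^{k-1}\,\frac{\kappa d^2}\gamma+\kappa\sum_{j=1}^k\frac{d^{k-j}}{j!}\Big(\frac{d^2}\gamma\Big)^j\le e\kappa\Lambda\le\Lambda .$$
For every $L\in\cL$, the definition of $L_{t+1}$ gives
$$\|L_{t+1}-L\|^2\le\|L_t-L\|^2-2h\big(L_t(q_t)-L(q_t)\big)+h^2\Lambda^2 .$$
Summing over $t$, we get
\begin{equation}\label{regret}
\frac1T\sum_{t=1}^T\big(L_t(q_t)-L(q_t)\big)\le\frac{2d^{2k}}{hT}+\frac{h\Lambda^2}2\le\frac\kappa2 .
\end{equation}
Take for $L$ the evaluation at a unit vector $u$. Since $z\mapsto q_z(u)$ is concave and the pair is accepted,
\begin{equation}\label{payoff}
q_Z(u)\ge\frac1T\sum_{t=1}^Tq_t(u)\ge\frac{3\kappa}2\ge\kappa .
\end{equation}
The first claim follows because $\omega\ge0$. Now let $W=\Pn\,\omega(\ip u{Z_i}/B)$, so that $\Pn\ip u{Z_i}^2\le4B^2W$. By (\ref{payoff}) and the Cauchy--Schwarz inequality,
$$\kappa W\le\Pn\big[\ip u{Z_i}\ip u{G_i}\big]\le2B\sqrt{2W}.$$
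Thus $W\le8B^2/\kappa^2=1/\gamma$. Keeping only the $j$-th term of $\omega$ gives the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onestep}]
Put $\eta=\eps+\|\delta_0\|^2$.

\emph{The contrast is small at $\delta_0$.} Let $p\in\cP$, $f=\clip\circ\, p\circ\psi$ and $e_i=(|p(Z_i)|-1)_+$. Then
$$|p(Z_i)-f(X_i)|=(e_i-1)_+\le\min(e_i,\ e_i^2/4),$$
and consequently
$$(1-\ip{G_i}{\delta_0})\big(p(Z_i)-f(X_i)\big)-e_i^2\le|\ip{G_i}{\delta_0}|\,e_i-\tfrac34e_i^2\le\tfrac13\ip{G_i}{\delta_0}^2 .$$
The average of the right-hand side is at most $\|\delta_0\|^2$. The function $f$ is odd and bounded by $2$, so Lemmas \ref{odd} and \ref{uniform} iii) give
$$\Pn\big[(1-\ip{G_i}{\delta_0})f(X_i^0)\big]\le2\|\delta_0\|^2+\eps .$$
Replacing $X_i^0$ by $X_i$ changes this average by at most
$$4\,\Pn\big[I_i(1+|\ip{G_i}{\delta_0}|)\big]\le4\eps+4\sqrt{2\eps}\,\|\delta_0\|\le8\eps+2\|\delta_0\|^2 .$$
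Adding the three bounds, we obtain
\begin{equation}\label{upper}
S_n(\hat\delta)\le S_n(\delta_0)\le9\eps+5\|\delta_0\|^2\le10\eta .
\end{equation}

\emph{A sine separates $\hat\delta$ from $\delta_0$.} Write $\hat\delta-\delta_0=\|\hat\delta-\delta_0\|\,u$ with $\|u\|=1$, and set
$$s_0=\frac{\kappa\sqrt\gamma}{16B^2},\qquad s=s_0\min\big(1,\ \sqrt k\,\eta^{1/(2k)}\big).$$
Let $p(z)$ be the Taylor polynomial of order $k-1$ of $\sin(s\ip uz)$. Its nonzero coefficients are $\pm s^{|\beta|}u^\beta/\beta!$, so $p$ and $-p$ belong to $\cP$. By Taylor's formula and Proposition \ref{transform} ii),
$$R^2:=\Pn\big(p(Z_i)-\sin(s\ip u{Z_i})\big)^2\le\frac{s^{2k}\,\Pn\ip u{Z_i}^{2k}}{(k!)^2}\le\frac{(2Bs)^{2k}}{\gamma\,k!}.$$
We use this in two ways. As $2Bs\le1$ and $k\ge2$, we have $\sqrt2R\le4B^2s^2/\sqrt\gamma$. As $k^k\le e^kk!$ and $4eB^2s_0^2\le\gamma\le1$, we also have $R^2\le\eta$.

From $|\sin x-x|\le x^2/2$, the Cauchy--Schwarz inequality and Proposition \ref{transform} ii), we get
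$$\Pn\big[\ip u{G_i}\,p(Z_i)\big]\ge\kappa s-\frac{s^2}{\sqrt2}\big(\Pn\ip u{Z_i}^4\big)^{1/2}-\sqrt2R\ge\kappa s-\frac{8B^2s^2}{\sqrt\gamma}\ge\frac{\kappa s}2 .$$
Since the sine is bounded by one, $\Pn(|p(Z_i)|-1)_+^2\le R^2\le\eta$. We now use $p$ in the definition of $S_n(\delta_0)$ and $-p$ in that of $S_n(\hat\delta)$. With (\ref{upper}), this gives
$$20\eta\ge S_n(\delta_0)+S_n(\hat\delta)\ge\Pn\big[\ip{G_i}{\hat\delta-\delta_0}\,p(Z_i)\big]-2\eta\ge\frac{\kappa s}2\|\hat\delta-\delta_0\|-2\eta .$$
Hence $\|\hat\delta-\delta_0\|\le44\eta/(\kappa s)\le44\,r_k(\eta)/(\kappa s_0)=C_1r_k(\eta)$. It remains to note that $\theta^+-\theta_0=\sigma(\hat\delta-\delta_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The running time was bounded in Section \ref{cost}. We work on $\cE$.

Consider the $l$-th coordinate of $\xi$. By symmetry, each of the half-lines $(-\infty,0)$ and $(0,\infty)$ has probability at most $1/2$. By symmetry and (\ref{scale}), each of $(-\infty,-\rho)$ and $(\rho,\infty)$ has probability at most $(1-\alpha)/2$. The empirical distribution function of the $Y_{il}-\theta_{0l}$ is within $2\eps<\alpha/4$ of that of this coordinate. Therefore
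$$\theta_{0l}-\rho\le a_l\le\theta_{0l}\le b_l\le\theta_{0l}+\rho .$$
If $a=b$ the output is exact. Otherwise, writing $\Delta_j=\|\theta^{(j)}-\theta_0\|$, we have $\Delta_0\le c_1\sigma_0$ and $\sigma_0\le2\rho\sqrt d/c_1$.

We show by induction that $\Delta_j\le c_1\sigma_j$ for all $j$. A rejected step clearly preserves this. For an accepted step, note that $r_k$ is subadditive and that $r_k(x^2)\le2x^{3/2}\le x/(4C_1)$ for $0\le x\le c_1$. Proposition \ref{onestep} then gives
\begin{equation}\label{contract}
\Delta_{j+1}\le C_1\sigma_j\,r_k(\eps)+\Delta_j/4 .
\end{equation}
By $r_k(\eps)\le2\eps^{3/4}$ and (\ref{eps0}), this is at most $c_1\sigma_j/2=c_1\sigma_{j+1}$.

By Proposition \ref{transform} i), a rejection can occur only when $\sigma_j<\rho$. Hence $\sigma_{j+1}\le\max(\sigma_j/2,\,2\rho)$, and $\sigma_j\le2\rho$ for all $j\ge N_0$. Put $A=3C_1\rho\,r_k(\eps)$ and $x_j=(\Delta_j-A)_+/\sigma_j$. We claim that $x_{j+1}\le x_j/2$ for $j\ge N_0$. At a rejected step the numerator is unchanged and the denominator doubles. At an accepted step the denominator is halved, while (\ref{contract}) gives $\Delta_{j+1}-A\le(\Delta_j-A)/4$. It follows that $x_N\le c_1/n$. Since $1/n\le\eps$,
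$$\Delta_N\le A+2\rho c_1/n\le4C_1\rho\,r_k(\eps),$$
as required.
\end{proof}

\begin{lemma}\label{matching}{\bf (Moment matching with symmetric inliers)}
Let $\lambda:=12\sqrt k\,\eps^{1/(2k)}\le1$ and $\mu=\eps/(2\lambda)$. There are compactly supported laws $A,A'$ on $\R$, with $A$ symmetric about $0$ and of variance at most $3$, such that $(1-\eps)A+\eps A'$ has the same moments as $\cN(\mu,1)$ up to order $2k+1$.
\end{lemma}

\begin{proof}
Note that $\eps\le1/144$ and $\mu\le1/24$. Put $R=3k/\lambda=\sqrt k\,\eps^{-1/(2k)}/4$.

\emph{Odd moments.} V.~Markov's coefficient inequality (see Rivlin, 1990) implies that an odd polynomial of degree at most $m$, with $m$ odd, which is bounded by $1$ on $[-1,1]$ has its $j$-th derivative at $0$ bounded by $m^j$. So if $p$ is odd, of degree at most $2k+1$ and bounded by $1$ on $[-R,R]$, then $|p^{(j)}(0)|\le\lambda^j$. The moments of $\mu+g$ being nonnegative,
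$$|Ep(\mu+g)|\le\sum_{j\text{ odd}}\frac{\lambda^j}{j!}E(\mu+g)^j=e^{\lambda^2/2}\sinh(\lambda\mu)\le\eps .$$
By the Hahn--Banach and Riesz theorems, there is a signed measure $\nu$ on $[-R,R]$, with $|\nu|(\R)\le\eps$, such that $\int p\,d\nu=Ep(\mu+g)$ for all odd $p$ of degree at most $2k+1$. Replacing $\nu$ by its odd part, we may assume that $\nu$ is odd. Then $|\nu|$ is symmetric.

\emph{Even moments.} For $q$ of degree at most $2k+1$, define
$$\Phi(q)=\tfrac12E\big[q(g+\mu)+q(g-\mu)\big]-\int q\,d|\nu| .$$
This functional vanishes on odd polynomials. Let $p$ have degree at most $k$, with $Ep(g)^2=1$. The first term of $\Phi(p^2)$ equals $e^{-\mu^2/2}E[p(g)^2\cosh(\mu g)]\ge1/2$. Let $H_j$ be the orthonormal Hermite polynomials and $s=k/R^2\le1/9$. For $|x|\le R$, the Cauchy--Schwarz inequality and Mehler's formula give
$$p(x)^2\le\sum_{j\le k}H_j(x)^2\le s^{-k}\sum_{j\ge0}s^jH_j(x)^2=\frac{s^{-k}e^{sx^2/(1+s)}}{\sqrt{1-s^2}}\le2\Big(\frac{eR^2}k\Big)^k=\frac2\eps\Big(\frac e{16}\Big)^k<\frac1{2\eps}.$$
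Hence $\Phi(p^2)>0$. By Gaussian quadrature, $\Phi$ is represented up to degree $2k+1$ by a positive measure with finitely many atoms. Its symmetrization $A_0$ represents $\Phi$ too.

The positive measure $A_0+(|\nu|+\nu)$ has the moments of $\cN(\mu,1)$ up to order $2k+1$, and in particular has mass one. As $A_0(\R)\ge1-\eps$, it can be written $(1-\eps)A+\eps A'$ with $A=A_0/A_0(\R)$. The variance of $A$ is at most $(1+\mu^2)/(1-\eps)\le3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $X$ follow the mixture of Lemma \ref{matching}, independently of $g$, and put $W=(X-\mu+g)/\sqrt2$. Then $W$ has the moments of $\cN(0,1)$ up to order $2k+1$. Since $X$ is bounded, the density $w$ of $W$ with respect to $\cN(0,1)$ is bounded. Thus $w=1+\sum_{j\ge2k+2}w_jH_j$, and $\chi=\sum_jw_j^2$ is finite and depends only on $(k,\eps)$.

For a unit vector $v$, let $Q_v$ have density $w(\ip v\cdot)$ with respect to $Q_0=\cN(0,I_d)$. It is of the form $(1-\eps)P_v+\eps P_v'$, where $P_v$ is symmetric about $-\mu v/\sqrt2$ and has covariance at most $2I_d$. The law $Q_0$ is also of the required form, with center $0$.

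Hoeffding's inequality, applied to random sign vectors, provides a set $\mathcal V$ of $\lfloor\exp(d^{1/3}/5)\rfloor$ unit vectors whose pairwise inner products are at most $d^{-1/3}$ in absolute value. For distinct $v,v'\in\mathcal V$, and $d^{2/3}\ge2\chi$,
$$\int\big(w(\ip vx)-1\big)\big(w(\ip{v'}x)-1\big)\,dQ_0(x)=\sum_jw_j^2\ip v{v'}^j\le\chi d^{-(2k+2)/3}\le\tfrac12d^{-2k/3}.$$
Let $|f|\le1$, and suppose that $\int f\,d(Q_v-Q_0)>d^{-k/3}$ for $m$ vectors $v\in\mathcal V$. Summing over these vectors and applying the Cauchy--Schwarz inequality in $L^2(Q_0)$, we get $m^2d^{-2k/3}\le m\chi+\frac12m^2d^{-2k/3}$, so $m\le2\chi d^{2k/3}$. The same holds for $-f$. The answer $\int f\,dQ_0$ is therefore valid for all but $4\chi d^{2k/3}$ of the laws $Q_v$.

Run the algorithm with the answers $\int f\,dQ_0$. For large $d$ we have $4\chi d^{2k/3}\exp(d^{1/4})\le|\mathcal V|/3$. By averaging, there is $v\in\mathcal V$ such that, with probability at least $2/3$, all these answers are valid for $Q_v$. Under $Q_v$ we give the answer $\int f\,dQ_0$ whenever it is valid, and the exact answer otherwise.

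Let $\Delta=\eps^{1-1/(2k)}/(70\sqrt k)$, and note that the two centers are at distance $\mu/\sqrt2>2\Delta$. If the output under $Q_0$ has norm at least $\Delta$ with probability at least $1/3$, then $Q_0$ is the required law. If not, the output under $Q_v$ has norm less than $\Delta$ with probability at least $1/3$, and its error then exceeds $\Delta$.
\end{proof}

\end{document}
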